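\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\Ct}{C^+_{\rm tem}}

\begin{document}

\title[Pathwise non-uniqueness for super-Brownian motion]{Pathwise non-uniqueness for the stochastic heat equation of super-Brownian motion}
\author{Claude}
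\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that pathwise uniqueness fails for nonnegative solutions of
\[
\partial_t u=\tfrac12\partial_x^2u+\sqrt u\,\dot W,\qquad t>0,\ x\in\R,
\]
where $\dot W$ is a space-time white noise. For every nonzero initial value there are two different nonnegative solutions driven by the same noise, and no solution is adapted to the filtration of the noise. Pathwise uniqueness also fails, on the line and on bounded intervals, for diffusion coefficients whose square has a simple zero at the origin. This includes the Wright--Fisher noise $\sqrt{u(1-u)}\,\dot W$.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{sec:intro}

This paper is concerned with the uniqueness of nonnegative solutions of the stochastic heat equation
\begin{equation}\label{SHE}\tag{SHE}
\left\{\begin{aligned}
\partial_tu&=\tfrac12\partial_x^2u+f(u)+g(u)\,\dot W,\qquad t>0,\\
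u(0,\cdot)&=u_0,
\end{aligned}\right.
\end{equation}
in one space dimension. Here $\dot W$ is a space-time white noise and $f(0)=g(0)=0$. One says that \emph{pathwise uniqueness} holds if any two solutions on the same filtered probability space, with the same noise and the same initial value, are equal almost surely.

For locally Lipschitz coefficients of linear growth the equation is well posed. The basic theory is due to Walsh \cite{Wal}. On bounded domains, van Neerven, Veraar and Weis \cite[Theorem 10.2]{NVW} obtain existence and uniqueness, also for operators of higher order, from their theory of stochastic evolution equations in UMD spaces. The two principal equations of this form in population theory are not covered by such results. They have $g(u)=\sqrt u$ and $g(u)=\sqrt{u(1-u)}$, so that the Lipschitz condition fails at the zeros of $g$. For ordinary stochastic differential equations a square root singularity is harmless, by the theorem of Yamada and Watanabe \cite{YW}.

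Konno and Shiga \cite{KS} and Reimers \cite{Rei} showed that the density of super-Brownian motion solves \eqref{SHE} with $f=0$ and $g(u)=\sqrt u$. Nonnegative solutions of this equation are unique in law. Whether they are pathwise unique is a long-standing problem; see \cite{Per,MP,MMP14,Chen}. To the best of our knowledge it has remained open. Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $g$ is H\"older continuous of order greater than $\frac34$, and the order $\frac34$ is treated in a recent preprint of Li, Xiong and Yang \cite{LXY}. Mueller, Mytnik and Perkins \cite{MMP14} disproved uniqueness for $g(u)=|u|^\gamma$, $\gamma<\frac34$, among solutions which may change sign. For nonnegative solutions, counterexamples are known when an immigration term is added to the equation. These are due to Burdzy, Mueller and Perkins \cite{BMP} for $\gamma<\frac12$ and to Chen \cite{Chen} for $\gamma=\frac12$. All these counterexamples rest on mass emerging from the zero solution, which is impossible for nonnegative solutions without immigration. We also mention that Xiong \cite{Xio} proved pathwise uniqueness for an equation, driven by a different noise, for the distribution function of super-Brownian motion.

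We shall answer the question in the negative. Let us describe the idea for $f=0$ and $g(u)=\sqrt u$. Consider two solutions $u$ and $v$ driven by white noises with correlation $\rho<1$. The quadratic variation of $u-v$ is the space-time measure
\[
Q(dt\,dx)=(u+v-2\rho\sqrt{uv})\,dt\,dx.
\]
Let $q$ be the least possible expectation of $Q(\text{unit box})\wedge1$, given that the initial value of $u$ has size of order one near the box. This number is positive because $\rho<1$. We show that it cannot be small, by combining three facts.

First, the equation and the correlation are invariant under scaling. A box of width $\delta$ and duration $\delta^2$ in which $u$ starts with size $\delta$ therefore contributes at least $\delta^4q$ to $Q$ on average. Second, near the boundary of the support of $u$ there are at least of order $\delta^{-2-\kappa}$ such boxes, for some $\kappa>0$. Taking $\delta^2=q$, we find that the masses of $u$ and $v$ on an isolated piece of their supports come to differ by about $q^{1-\kappa/4}$. Third, these two masses are Feller diffusions, and no adapted coupling keeps two Feller diffusions very close. An initial difference $\e$ produces an expected quadratic variation of order at least $\e^p$, for every $p>1$. Up to logarithms we arrive at $q\gtrsim q^{p(1-\kappa/4)}$. For $p$ close to $1$ this bounds $q$ from below independently of $\rho$, and it remains to let $\rho\uparrow1$.

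In the statement of our main result, $\Ct$ denotes the set of continuous functions $\mu:\R\to[0,\infty)$ such that $\sup_x\mu(x)e^{-\lambda|x|}<\infty$ for all $\lambda>0$.

\begin{theorem}\label{thm:main}
Consider \eqref{SHE} on $\R$ with $g(u)=\sqrt u$ and with $f=0$ or, more generally, with a Lipschitz function $f$ satisfying $f(0)=0$. Let $u_0\in\Ct$ be nonzero and let $T>0$. Then:
\begin{enumerate}
\item {\rm(Non-uniqueness)} On some filtered probability space there are two nonnegative solutions with initial value $u_0$, driven by the same white noise, which differ on $[0,T]\times\R$ with positive probability.
\item {\rm(Absence of strong solutions)} No nonnegative solution on $[0,T]$ with initial value $u_0$ is adapted to the augmented filtration of the white noise which drives it.
\end{enumerate}
\end{theorem}

By (2), no approximation scheme which is adapted to the noise can converge to a solution in probability. The proof uses neither the branching property nor uniqueness in law, and it extends to other coefficients.

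\begin{theorem}\label{thm:general}
Let $S=\R$, or let $S$ be a bounded open interval with Dirichlet or Neumann boundary conditions. Assume that:
\begin{itemize}
\item[(i)] $f,g:[0,\infty)\to\R$ are continuous and of linear growth, $g\ge0$, and $f(0)=g(0)=0$;
\item[(ii)] $f$ is Lipschitz continuous near $0$;
\item[(iii)] $g^2$ is continuously differentiable near $0$ and $(g^2)'(0)>0$.
\end{itemize}
Then pathwise uniqueness fails for nonnegative solutions of \eqref{SHE} on $S$. More precisely, if $z\in S$ and $\phi\in C_{\rm c}(\R)$ is nonnegative and nonzero, it fails for the initial value $u_0(x)=\delta\phi((x-z)/\delta)$ for all sufficiently small $\delta>0$.
\end{theorem}

Some of the ingredients have precedents. Obtaining two solutions as a limit of perturbed ones which stay apart goes back to Barlow \cite{Bar}, and correlated copies of the noise were used for a related purpose by Tsirelson \cite{Tsi}. The second fact above is a quantitative form of a discovery of Mueller, Mytnik and Perkins \cite{MMP17}, who proved that the boundary of the zero set of super-Brownian motion has positive Hausdorff dimension with positive probability. We take from their work the idea of linearizing about the very singular solution of \cite{BPT}, together with the resulting eigenvalue inequality. The submartingale argument by which we count boxes is different. The third fact is related to the poor strong approximability of squared Bessel processes of small dimension, cf.\ \cite{HJ}.

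The paper is organized as follows. Section \ref{sec:prelim} contains the definitions and some standard facts. In Section \ref{sec:gaps} we estimate the probability that a gap in the support forms and persists, and in Section \ref{sec:boundary} we count boxes near the boundary of the support. The growth of mass differences is studied in Section \ref{sec:amplify}. These estimates are combined in Section \ref{sec:sensitive}. Theorems \ref{thm:main} and \ref{thm:general} are deduced in Section \ref{sec:appl}.

We write $u_t=u(t,\cdot)$ and $\lb\mu,\phi\rb=\int_\R\mu\phi\,dx$. Square brackets denote quadratic covariations, and the \emph{drift} of a semimartingale is the time derivative of its finite variation part. The letters $c,C$ stand for positive constants which may change from one occurrence to the next. Unless stated otherwise they are absolute. In particular, they do not depend on the solutions or on the parameters $\rho$ and $\eta$ introduced below.

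\section{Preliminaries}\label{sec:prelim}

\paragraph{\bf Solutions and pairs}
Filtrations are assumed to satisfy the usual conditions. With the topology given by the norms in its definition, $\Ct$ is a Polish space. Let $f,g$ satisfy condition (i) of Theorem \ref{thm:general}, and let $W$ be a white noise relative to a filtration $(\F_t)_{t\ge0}$. A \emph{solution} of \eqref{SHE} on $\R$ is a continuous adapted $\Ct$-valued process $u$ such that
\begin{equation}\label{eq:weak}
d\lb u_t,\phi\rb=\big(\tfrac12\lb u_t,\phi''\rb+\lb f(u_t),\phi\rb\big)\,dt+\int_\R g(u_t(x))\phi(x)\,W(dt\,dx)
\end{equation}
for all $\phi\in C_{\rm c}^\infty(\R)$. Thus solutions are always nonnegative. Initial values are deterministic. On a bounded interval one uses test functions satisfying the boundary conditions.

By approximation, \eqref{eq:weak} extends to time-dependent test functions, with the additional drift $\lb u_t,\partial_t\phi\rb$. We shall use smooth test functions which decay exponentially together with their derivatives, and compactly supported ones which are Lipschitz in $t$ and bounded in $W^{2,1}(\R)$. The latter are allowed because $u$ is continuous.

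Let $\rho\in[0,1]$. A \emph{$\rho$-pair} consists of two solutions $u,v$ with the same coefficients, driven by $W$ and $\rho W+\sqrt{1-\rho^2}\,W^\perp$ respectively. Here $(W,W^\perp)$ is a pair of independent white noises relative to one filtration. The initial values of $u$ and $v$ may differ. The laws of $\rho$-pairs are the solutions of the martingale problem in which the martingale parts $M^u(\phi)$ and $M^v(\psi)$ of \eqref{eq:weak} have their usual quadratic variations and
\[
d[M^u(\phi),M^v(\psi)]_t=\rho\,\lb g(u_t)g(v_t),\phi\psi\rb\,dt.
\]
We need the following standard facts.
\begin{itemize}
\item[(P1)] A $\rho$-pair exists for all initial values in $\Ct$. A $\rho$-pair given up to a bounded stopping time can be continued on an extension of the probability space. The same is true on bounded intervals.
\item[(P2)] The laws of all solutions with a given initial value, and with coefficients obeying a common linear growth bound, are tight in $C([0,\infty);\Ct)$. For fixed coefficients and initial values, a weak limit of $\rho_n$-pairs with $\rho_n\to\rho$ is the law of a $\rho$-pair.
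\item[(P3)] For fixed $t$, the conditional law of $(u_{t+\cdot},v_{t+\cdot})$ given $\F_t$ is almost surely the law of a $\rho$-pair starting from $(u_t,v_t)$.
\end{itemize}
Existence and tightness follow from the construction in \cite{Shi}: one approximates $f$ and $g$ by Lipschitz functions vanishing at $0$, solves both equations with the given noises, and passes to a weak limit. The other assertions are general properties of martingale problems.

\medskip
\paragraph{\bf Admissible coefficients and scaling}
Let $0<\eta\le\frac1{10}$. We call $(f,g)$ \emph{$\eta$-admissible} if $g\ge0$, $f(0)=g(0)=0$, and for all $a,b\ge0$,
\begin{equation}\label{eq:adm}
|f(a)-f(b)|\le\eta|a-b|,\qquad |g(a)^2-g(b)^2-(a-b)|\le\eta|a-b|.
\end{equation}
From now until the end of Section \ref{sec:sensitive} all coefficients are $\eta$-admissible. A reader interested only in super-Brownian motion may put $\eta=0$ in all estimates.

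With a $\rho$-pair we associate the density and the measure
\[
r=g(u)^2+g(v)^2-2\rho\,g(u)g(v),\qquad Q(\Gamma)=\iint_\Gamma r\,dt\,dx.
\]
Since $r\ge(g(u)-g(v))^2$ and $(1+\eta)(1-\eta)^{-2}\le1+4\eta$, we obtain from \eqref{eq:adm} that
\begin{equation}\label{eq:r1}
(u-v)^2\le2(1+4\eta)\,r\,(u+v).
\end{equation}
In particular $|u-v|\le\frac12(u+v)+\frac32r$. This gives the first of the pointwise bounds
\begin{equation}\label{eq:r2}
v\le3u+3r,\qquad \tfrac12(1-\rho)u\le r\le2(u+v);
\end{equation}
the other two are immediate from the definition of $r$.

For $z\in\R$ and $0<\delta\le1$ put
\[
\Theta_{z,\delta}\mu(\xi)=\delta^{-1}\mu(z+\delta\xi).
\]
Given $\F_t$, the process $t'\mapsto(\Theta_{z,\delta}u_{t+\delta^2t'},\Theta_{z,\delta}v_{t+\delta^2t'})$ is a $\rho$-pair with coefficients
\begin{equation}\label{eq:scaled}
f_\delta(a)=\delta f(\delta a),\qquad g_\delta(a)=\delta^{-1/2}g(\delta a).
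\end{equation}
These are again $\eta$-admissible. The measure of the rescaled pair is $\delta^{-4}$ times the image of $Q$ under the change of variables.

Finally, we put $w(x)=1/\cosh x$ and note that $|w'|,|w''|\le w$. For $\lambda\ge1$ the process $e^{-t}\lb u_t,w(\cdot/\lambda)\rb$ is a nonnegative local supermartingale. Hence
\begin{equation}\label{eq:mean}
\E\lb u_t,w(\cdot/\lambda)\rb\le e^t\lb u_0,w(\cdot/\lambda)\rb.
\end{equation}

\section{Gaps in the support}\label{sec:gaps}

The next lemma is a local version of the compact support property, proved by the usual method of exponential submartingales (cf.\ \cite{Per}). For an interval $I$ we denote by $I'$ the concentric interval of half the length.

\begin{lemma}\label{lem:gap}
Let $u$ be a solution, let $I$ be an interval of length $2L\ge8$, and let $0<a\le1\le T$ and $M>0$. Then
\[
\P\Big(u\not\equiv0\text{ on }[a,T]\times I',\ \int_0^T\!\!\int_Iu\le M\Big)
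\le Ce^{CT}\Big(\frac1a\int_Iu_0+Me^{-L/2}\Big).
\]
\end{lemma}

If $u_0=0$ on $I$, we may let $a\downarrow0$ in this estimate.

\begin{proof}
We may assume that $I=[-L,L]$. For $\e>0$ put
\[
d(x)=(|x|-L/2)_+,\qquad m(t,x)=\e+(a-t)_++d(x)^2,\qquad \psi=w(d)/m.
\]
Differentiation gives $|\partial_t\psi|+|\partial_x^2\psi|\le Cw(d)(m^{-1}+m^{-2})$ almost everywhere. We have $w(d)\ge\frac12$ if $d\le1$, and $m\ge1$ if $d\ge1$. Therefore $|\partial_t\psi|+|\partial_x^2\psi|\le C_0(\psi+\psi^2)$ with an absolute constant $C_0$.

Let $C_1=8(C_0+1)$. Let $\chi$ be a smooth cutoff function supported in $I$, equal to $1$ on $[-L+1,L-1]$, with $0\le\chi\le1$ and $|\chi'|+|\chi''|\le C$. On $[0,T]\times\R$ the function $\phi=C_1e^{C_1(T-t)}\chi\psi$ satisfies
\[
\partial_t\phi+\tfrac12\partial_x^2\phi+\phi\le\tfrac18\phi^2+b\one_I,\qquad b=Ce^{C_1T-L/2}.
\]
On $[-L+1,L-1]$ this follows from the choice of $C_1$. On the rest of $I$ it holds because $\psi$ and its derivatives are bounded there by $Ce^{-L/2}$.

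Since $|f(u)|\le u$ and $g(u)^2\ge\frac12u$, It\^o's formula shows that
\[
\exp\Big(-\lb u_t,\phi_t\rb-\frac18\int_0^t\lb u_s,\phi_s^2\rb\,ds+b\int_0^t\!\!\int_Iu\Big)
\]
is a local submartingale. Stop it at $\sigma=T\wedge\inf\{t:\int_0^t\int_Iu>M\}$. It is then bounded, and we get
\[
\E\exp\Big(-\frac18\int_0^\sigma\lb u_s,\phi_s^2\rb\,ds\Big)\ge\exp\Big(-\frac{C_1e^{C_1T}}{a}\int_Iu_0-bM\Big).
\]
On $[a,T]\times I'$ we have $\phi\ge1/\e$. Hence, as $\e\downarrow0$, the random variable on the left tends to $0$ on the event in the statement. The result follows from $1-e^{-y}\le y$.
\end{proof}

\section{Boundary configurations}\label{sec:boundary}

In this section we look for points near which a solution has size $\delta$ on the spatial scale $\delta$. In self-similar variables the heat operator becomes
\[
\cL\phi(\xi)=\tfrac12\phi''(\xi)+\tfrac12\xi\phi'(\xi)+\phi(\xi).
\]
We begin by constructing two test functions. What matters is the strict inequality $\theta<\frac12$, which corresponds to the inequality $\lambda_0<1$ in \cite{MMP17}.

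\begin{lemma}\label{lem:profiles}
There exist $\theta\in(0,\frac12)$, $\ell>0$, and functions $F,\varphi:\R\to[0,\infty)$ with the following properties:
\begin{enumerate}
\item $F$ is smooth, $F\ge cw$, $F+|F'|+|F''|\le Cw$, and $\frac12F^2-\cL F\ge cF$;
\item $\varphi\in W^{2,1}(\R)$ vanishes outside $(-\ell,\ell)$ and is smooth and strictly positive on $(-\ell,\ell)$;
\item $\cL\varphi/\varphi\ge F-\theta$ on $(-\ell,\ell)$, and $\cL\varphi/\varphi\to\infty$ at $\pm\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Brezis, Peletier and Terman \cite{BPT}, there is a smooth, even, strictly positive function $F_*$ such that
\[
\cL F_*=\tfrac12F_*^2,\qquad F_*(\xi)\sim c|\xi|e^{-\xi^2/2}\quad\text{as }|\xi|\to\infty.
\]
(The function $t^{-1}F_*(x/\sqrt t)$ is the very singular solution of $\partial_tV=\frac12\partial_x^2V-\frac12V^2$.) Writing the equation as $(e^{\xi^2/2}F_*')'=e^{\xi^2/2}(F_*^2-2F_*)$, we see that $F_*'$ and $F_*''$ are bounded by a polynomial times $e^{-\xi^2/2}$. Differentiating it gives
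\[
(F_*-\cL)F_*'=\tfrac12F_*'.
\]
The operator $F_*-\cL$ is symmetric in $L^2(e^{\xi^2/2}d\xi)$, with Rayleigh quotient
\[
\int\big(\tfrac12(\psi')^2+(F_*-1)\psi^2\big)e^{\xi^2/2}\,d\xi\Big/\int\psi^2e^{\xi^2/2}\,d\xi.
\]
This quotient equals $\frac12$ for $\psi=|F_*'|$. If $\frac12$ were its minimum, then $|F_*'|$ would solve the Euler--Lagrange equation, which is a linear ordinary differential equation of second order. Being nonnegative and zero at the origin, it would vanish identically. Thus the infimum is less than $\frac12$. By truncation, for $\ell$ large the first Dirichlet eigenvalue $\theta_*$ of $F_*-\cL$ on $(-\ell,\ell)$ is less than $\frac12$. Let $\varphi_*$ be a positive eigenfunction, extended by zero. Its one-sided derivatives at $\pm\ell$ do not vanish.

For small $\e>0$ put $F=(1+\e)F_*+\e^2w$ and $\varphi=\varphi_*^{1+\e}$. Then (2) holds, and
\[
\frac{\cL\varphi}{\varphi}=(1+\e)(F_*-\theta_*)-\e+\frac{\e(1+\e)}2\Big(\frac{\varphi_*'}{\varphi_*}\Big)^2.
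\]
This gives (3) for any positive $\theta$ with $(1+\e)\theta_*+\e+\e^2\le\theta<\frac12$. Furthermore,
\[
\tfrac12F^2-\cL F\ge\tfrac\e2F_*^2-\e^2\cL w.
\]
We have $\cL w\le(\frac32-\frac12\xi\tanh\xi)w\le-w$ for $|\xi|\ge6$, and $F_*$ is bounded away from zero on $[-6,6]$. For small $\e$ the right-hand side is therefore at least $\e^2w$ on all of $\R$. Fixing such an $\e$ proves (1).
\end{proof}

Fix $\alpha\in(1,2)$ with $\alpha\theta<\frac12$, and fix $K_0$ such that $K_0w(y)+y\tanh y\ge12$ for all $y\in\R$. We shall use two families of weights, indexed by $s\in(0,1]$:
\[
\text{(I)}\quad F_s(\xi)=F(\xi),\qquad\qquad\text{(II)}\quad F_s(\xi)=K_0\,w(s^{1/4}\xi).
\]
The first serves to count boundary points, and the second to isolate a piece of the support. Let $u$ be a solution, $z\in\R$ and $s_0\in[\frac12,1]$. For $0\le t<s_0$ we write $s=s_0-t$ and
\[
\mu_t=\Theta_{z,\sqrt s}\,u_t,\qquad A_t=\lb\mu_t,\varphi\rb,\qquad B_t=\lb\mu_t,F_s\rb,\qquad H_t=A_t^\alpha e^{-B_t}.
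\]
In both cases $\varphi\le CF_s$, so that $A\le CB$. It follows that $H\le C$. It also follows that a positive lower bound for $H$ implies a positive lower bound for $A$ and an upper bound for $B$.

\begin{lemma}\label{lem:sub}
There exist $\eta_0\in(0,\frac1{10}]$ and, in each of the cases {\rm(I)} and {\rm(II)}, constants $h,\beta>0$ with the following property. Let $\eta\le\eta_0$ and $b>0$, and put
\[
G_t=\Psi\big(H_t-\min\{b/s,h\}\big),\qquad\Psi(y)=\frac{y_+^2}{y_++h}.
\]
Then $s^{-\beta}G_t$ is a submartingale on $[0,s_0)$. In case {\rm(I)} we have $\beta<\frac12$.
\end{lemma}

\begin{proof}
Write $\cG X$ for $s$ times the drift of a process $X$. We have $A_t=s^{-1}\lb u_t,\varphi((\cdot-z)/\sqrt s)\rb$, and similarly for $B_t$. Hence \eqref{eq:weak} gives
\[
\cG A\ge\lb\mu,\cL\varphi-\eta\varphi\rb,\qquad \cG B\le\lb\mu,\cL F_s-s\partial_sF_s+\eta F_s\rb.
\]
Up to factors in $[1-\eta,1+\eta]$, the quantities $\cG[A]$, $\cG[A,B]$ and $\cG[B]$ are equal to $\lb\mu,\varphi^2\rb$, $\lb\mu,\varphi F_s\rb$ and $\lb\mu,F_s^2\rb$. By It\^o's formula, on $\{A>0\}$ we have
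\begin{equation}\label{eq:GH}
\frac{\cG H}{H}\ge\frac{\alpha}{A}\lb\mu,k\varphi\rb+\Big\lb\mu,\frac{1-\eta}2F_s^2-\cL F_s+s\partial_sF_s-\eta F_s\Big\rb,
\end{equation}
where, on $(-\ell,\ell)$,
\[
k=\frac{\cL\varphi}\varphi-\eta-(1+\eta)F_s+\frac{\alpha-1}{4A}\,\varphi.
\]

The last term in \eqref{eq:GH} is at least $cB$. In case (I) this follows from Lemma \ref{lem:profiles}(1) if $\eta_0$ is small. In case (II) it follows from the choice of $K_0$, since with $y=s^{1/4}\xi$,
\[
\cL F_s-s\partial_sF_s=K_0\big(\tfrac12s^{1/2}w''(y)+\tfrac14yw'(y)+w(y)\big)\le\big(\tfrac32-\tfrac14y\tanh y\big)F_s.
\]
By Lemma \ref{lem:profiles}(3) we have $\alpha k\ge-\theta_1$ for a constant $\theta_1>0$. In case (I) we can take $\theta_1<\frac12$ if $\eta_0$ is small. Moreover, $k\ge1$ on all of $(-\ell,\ell)$ if $A$ is small enough. Indeed, the first term of $k$ is large near $\pm\ell$, and the last one is large elsewhere. If $H$ is small, then $A$ is small or $B$ is large. We conclude that there is a constant $h_0>0$ such that
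\[
\cG H\ge-\theta_1H\ \text{ on }\{H>0\},\qquad \cG H\ge H\ \text{ on }\{0<H\le h_0\}.
\]

Choose $\beta>\theta_1$, with $\beta<\frac12$ in case (I). Then choose $h>0$ so small that $\theta_1y+h\le\beta(y-2h)$ for all $y\ge h_0$. The function $\Psi$ is convex, its derivative is Lipschitz continuous, $0\le\Psi'\le1$, and $\Psi(y)\ge y-h$. Put $a=\min\{b/s,h\}$, so that $\cG a\le a$. Since $G$ vanishes when $A$ is near $0$, It\^o's formula applies and gives
\[
\cG G\ge\Psi'(H-a)\,(\cG H-a).
\]
The right-hand side is zero if $H\le a$ and nonnegative if $a<H\le h_0$. If $H>h_0$, it is at least $-(\theta_1H+h)\ge-\beta(H-2h)\ge-\beta G$. Thus $s^{-\beta}G_t$ is a local submartingale, and it is bounded on compact subintervals of $[0,s_0)$.
\end{proof}

From now on $\eta\le\eta_0$. With the constants $h$ and $\beta$ of case (I) we define
\[
\kappa=1-2\beta\in(0,1),\qquad
\sB=\big\{\mu\in\Ct:\ \lb\mu,\varphi\rb^\alpha e^{-\lb\mu,F\rb}>h\big\}.
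\]
The elements of $\sB$ will be called \emph{boundary configurations}. They satisfy $\lb\mu,\varphi\rb\ge c$ and $\lb\mu,w\rb\le C$.

\begin{corollary}\label{cor:reach}
Let $u$ be a solution.
\begin{enumerate}
\item If $u_0(0)>0$, there are $s\in(0,1)$ and $c(u_0)>0$, both depending only on $u_0$, such that $\P(\Theta_{0,\sqrt s}\,u_{1-s}\in\sB)\ge c(u_0)$.
\item There is an absolute constant $K_1>1$ with the following property. If $u_0\in\sB$ and $0<s\le1/K_1$, then with probability at least $s^{K_1}$ the function $\mu=\Theta_{0,\sqrt s}\,u_{1-s}$ satisfies
\begin{equation}\label{eq:island}
\int_{-\ell}^\ell\mu\ge\frac1{K_1},\qquad\int_\R\mu(\xi)\,w(s^{1/4}\xi)\,d\xi\le K_1.
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:sub} with $z=0$ and $s_0=1$, using case (I) for (1) and case (II) for (2). Choose $b>0$ with $H_0\ge2b$. In (2) this can be done with an absolute constant $b$. Then $\E G_t\ge s^\beta\Psi(b)$. For $s\le b/h$ we have $G_t\le C\one_{\{H_t>h\}}$, and therefore $\P(H_t>h)\ge c\Psi(b)s^\beta$. Both assertions follow.
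\end{proof}

The next proposition is the main estimate of this section.

\begin{proposition}\label{prop:count}
Let $u$ be a solution with $\int_{-\ell}^\ell u_0\ge1/K_1$ and $\lb u_0,w\rb\le K_1$. For $0<\delta\le c$ and $\frac12\le t_*\le1-\delta^2$, the Lebesgue measure of the set
\[
\Gamma=\{z\in[-\ell,\ell]:\ \Theta_{z,\delta}u_{t_*}\in\sB\}
\]
satisfies $\P(|\Gamma|\ge c\delta^{1-\kappa})\ge c$.
\end{proposition}

\begin{proof}
We use case (I) with $s_0=t_*+\delta^2$ and indicate the dependence on $z$ by a superscript. Some subinterval of $[-\ell,\ell]$ of length $\ell/2$ carries $u_0$-mass at least $1/(4K_1)$. For $x,z$ in this subinterval we have $|x-z|/\sqrt{s_0}\le\ell/\sqrt2$. Hence $A_0^z\ge c$ and $B_0^z\le C$ there, and we can fix an absolute $b>0$ such that $H_0^z\ge4b$ there. The process
\[
N_t=s^{-\beta}\int_{-\ell}^\ell G_t^z\,dz
\]
is then a nonnegative submartingale with $N_0\ge c$.

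Put $V_t^z(x)=s^{-1}F((x-z)/\sqrt s)$, so that $B_t^z=\lb u_t,V_t^z\rb$. The martingale part of $G^z$ has the form $\iint j_t^z(x)g(u_t(x))\,W(dt\,dx)$. From $(\Psi')^2\le4\Psi/h$, $\varphi\le CF$ and $A\le CB$ we get
\[
|j_t^z(x)|\le C\,(G_t^z)^{1/2}\,V_t^z(x).
\]
Note that $B^z\le C$ on $\{G^z>0\}$ and that $\int_\R V_t^z(x)\,dz=Cs^{-1/2}$. In particular $\lb u_t,(j^z_t)^2\rb\le C/s$, so the stochastic Fubini theorem applies. Together with the Cauchy--Schwarz inequality it yields
\[
\frac{d[N]_t}{dt}\le Cs^{-2\beta}\int_\R u_t(x)\Big(\int_{-\ell}^\ell j_t^z(x)\,dz\Big)^2dx
\le Cs^{-2\beta-\frac12}\int_{-\ell}^\ell G_t^zB_t^z\,dz\le\gamma(t)N_t,
\]
where $\gamma(t)=C(s_0-t)^{-\beta-\frac12}$.

Since $\beta<\frac12$, the function $\gamma$ is integrable on $(0,s_0)$. Define $\lambda$ by $1/\lambda(t)=1+\frac12\int_t^{s_0}\gamma$. Then $c\le\lambda\le1$ and $\lambda'=\frac12\gamma\lambda^2$. By It\^o's formula $e^{-\lambda(t)N_t}$ is a supermartingale, so
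\[
\E e^{-N_{t_*}}\le e^{-\lambda(0)N_0}\le1-c.
\]
Hence $\P(N_{t_*}\ge c)\ge c$. If $\delta^2\le b/h$, then $N_{t_*}\le C\delta^{-2\beta}|\Gamma|$. Since $2\beta=1-\kappa$, the proof is complete.
\end{proof}

\section{Amplification of mass differences}\label{sec:amplify}

Let $(u,v)$ be a $\rho$-pair and let $J$ be a bounded interval. We say that $J$ is \emph{isolated} at time $t$ if $u_t$ and $v_t$ vanish at all points within distance $1$ of the endpoints of $J$. Put
\[
D=\int_J(u-v),\qquad Z=\int_J(u+v),\qquad\Delta=\int_J|u-v|,\qquad R=\int_Jr.
\]
By \eqref{eq:r1}, \eqref{eq:r2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:RZ}
D^2\le\Delta^2\le2(1+4\eta)RZ,\qquad R\le2Z.
\end{equation}
As long as $J$ is isolated we may replace $\one_J$ by a smooth function whose derivatives are supported where $u=v=0$. Then $D$ and $Z$ are semimartingales. By \eqref{eq:weak} and \eqref{eq:adm}, their drifts $b_D,b_Z$ and their covariations satisfy
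\begin{equation}\label{eq:char}
\begin{gathered}
|b_D|\le\eta\Delta,\qquad|b_Z|\le\eta Z,\qquad\frac{d[D]}{dt}=R,\\
\Big|\frac{d[D,Z]}{dt}-D\Big|\le\eta\Delta,\qquad\Big|\frac{d[Z]}{dt}-(2Z-R)\Big|\le2\eta Z.
\end{gathered}
\end{equation}

With Lipschitz coefficients one expects a difference of size $\e$ to generate a quadratic variation of order $\e^2$. The following result shows that the exponent $2$ can here be replaced by any $p>1$.

\begin{proposition}\label{prop:amplify}
For $p\in(1,2)$ and $K\ge1$ there are constants $\eta_1,\Lambda,C_2>0$, depending only on $p$ and $K$, such that the following holds for $\eta\le\eta_1$. Let $\sigma\le\zeta$ be bounded stopping times and let $\Omega_0\in\F_\sigma$. Suppose that on $\Omega_0$ the interval $J$ is isolated during $[\sigma,\zeta]$ and $Z_\sigma\le K$. Then for all $T\ge1$,
\[
\E\big(\one_{\Omega_0}|D_\sigma|^p\big)\le C_2\Big(e^{-\Lambda T}+\P(\Omega_0\cap\{\zeta<\sigma+T\})+T\,\E\big(Q([\sigma,\sigma+T]\times J)\wedge1\big)\Big).
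\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $p$ and $K$. Since $(p-1)^2<p(p-1)$, there is $c_p\in(0,1)$ such that
\begin{equation}\label{eq:form}
\tfrac14p(p-1)\lambda^2-(p-1)\lambda\tau+\tau^2\ge c_p(\lambda^2+\tau^2),\qquad\lambda,\tau\in\R.
\end{equation}
Let $m=4/c_p$ and $K'=Ke^{m\pi/2}$. For $0\le Z<K'$ put
\[
\chi(Z)=\cos^m\Big(\frac1m\log_+\frac ZK\Big),\qquad\tau=\tan\Big(\frac1m\log_+\frac ZK\Big),
\]
and put $\chi(Z)=0$ for $Z\ge K'$. Then $\chi=1$ on $[0,K]$ and $\chi'$ is Lipschitz continuous. For $Z<K'$ we have
\[
\frac{Z\chi'}{\chi}=-\tau,\qquad\frac{Z^2\chi''}{\chi}=\tau^2+\tau-\frac{1+\tau^2}{m}\one_{\{Z>K\}}.
\]

Consider the bounded process $\Phi=|D|^p\chi(Z)$ on $\Omega_0$ during $[\sigma,\zeta]$. The functions $|\cdot|^p$ and $\chi$ have absolutely continuous derivatives, so It\^o's formula holds for each factor. The drift $b_\Phi$ of the product vanishes where $D=0$ or $Z\ge K'$. Elsewhere,
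\[
\frac Z\Phi\,b_\Phi=\frac{pZb_D}{D}-\tau b_Z+\frac{p(p-1)}2\frac{RZ}{D^2}-\frac{p\tau}{D}\frac{d[D,Z]}{dt}+\frac1{2Z}\frac{d[Z]}{dt}\,\frac{Z^2\chi''}{\chi}.
\]
Put $\lambda=\Delta/|D|\ge1$. By \eqref{eq:RZ} we have $RZ/D^2\ge\frac12(1-4\eta)\lambda^2$. Inserting this and \eqref{eq:char}, and using $Z<K'$, we obtain
\[
\frac Z\Phi\Big(b_\Phi+\frac12R|D|^p\chi''\Big)\ge\frac{p(p-1)}4\lambda^2-(p-1)\tau+\tau^2-\frac{1+\tau^2}m-C\eta(\lambda^2+\tau^2).
\]
By \eqref{eq:form} and the choice of $m$, the right-hand side is at least $c_p/2$ if $\eta_1$ is small. With $\Lambda=c_p/(2K')$ it follows that
\[
b_\Phi\ge\Lambda\Phi-CR\one_{\{Z\le K'\}}.
\]
Consequently, on $\Omega_0$ the process
\[
e^{-\Lambda(t-\sigma)}\Phi_t+C\int_\sigma^tR\one_{\{Z\le K'\}}\,dt',\qquad\sigma\le t\le\zeta\wedge(\sigma+T),
\]
is a bounded submartingale. Its initial value is $|D_\sigma|^p$. At the final time, the first term is at most $C(e^{-\Lambda T}+\one_{\{\zeta<\sigma+T\}})$. The integral is at most $Q([\sigma,\sigma+T]\times J)$, and by \eqref{eq:RZ} it is also at most $2K'T$. Taking expectations gives the result.
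\end{proof}

\section{Sensitivity to the noise}\label{sec:sensitive}

Let $\Pi_0=[0,2]\times[-1,1]$. For $\rho\in[0,1)$ we define
\[
q=q(\rho,\eta)=\inf\,\E\big(Q(\Pi_0)\wedge1\big).
\]
The infimum is taken over all $\eta$-admissible coefficients and all $\rho$-pairs with $u_0\in\sB$. No restriction is placed on $v_0\in\Ct$. By (P3) and scaling, every $\rho$-pair satisfies
\begin{equation}\label{eq:cell}
\E\Big(\delta^{-4}Q\big([t,t+2\delta^2]\times[z-\delta,z+\delta]\big)\wedge1\,\Big|\,\F_t\Big)\ge q\quad\text{on }\{\Theta_{z,\delta}u_t\in\sB\}
\end{equation}
for all $t\ge0$, $z\in\R$ and $0<\delta\le1$.

\begin{theorem}[Uniform sensitivity]\label{thm:sensitive}
There are absolute constants $\eta\in(0,\eta_0]$ and $q_*>0$ such that $q(\rho,\eta)\ge q_*$ for all $\rho\in[0,1)$.
\end{theorem}

\begin{proof}
We first check that $q>0$. Let $u_0\in\sB$ and $s\le\min\{1/K_1,\ell^{-2}\}$. By Corollary \ref{cor:reach}(2) we have $\int_{-1}^1u_{1-s}\ge s/K_1$ with probability at least $s^{K_1}$. By \eqref{eq:r2},
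\[
\E\big(Q(\Pi_0)\wedge1\big)\ge\frac{1-\rho}2\int_0^1\E\Big(1\wedge\int_{-1}^1u_t\Big)\,dt\ge c(1-\rho).
\]

It therefore suffices to derive a contradiction from the assumption that $q$ is positive and smaller than a suitable absolute constant. Put
\[
L=\log^2(1/q),\qquad T=L^{3/4},\qquad\delta=q^{1/2},\qquad\e=q^{1-\kappa/8}.
\]
We write $o(1)$ for quantities which tend to zero as $q\downarrow0$, uniformly in all other data. Note that $L^Cq=o(1)$, and that $e^{-cT}$ and $e^{CT-cL}$ are at most $q$ when $q$ is small. The constants in Steps 1--4 do not depend on $\eta\le\eta_0$. The value of $\eta$ will be fixed in Step 5.

\smallskip
{\em Step 1: Passing to a smaller scale.} Take a $\rho$-pair with $u_0\in\sB$ and $\E(Q(\Pi_0)\wedge1)\le2q$. We apply Corollary \ref{cor:reach}(2) with $s=L^{-8}$, condition on $\F_{1-s}$, and rescale by $\Theta_{0,\sqrt s}$. In the new variables, $\Pi_0$ contains the box
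\[
\Pi=[0,T+1]\times[-L^2,L^2].
\]
The measure $Q$ is multiplied by $s^{-2}$, and the event \eqref{eq:island} has probability at least $s^{K_1}$. Hence one of the conditional laws gives a $\rho$-pair, again denoted by $(u,v)$, such that
\begin{equation}\label{eq:start}
\int_{-\ell}^\ell u_0\ge\frac1{K_1},\qquad\lb u_0,w(\cdot/L^2)\rb\le K_1,\qquad\E\big(Q(\Pi)\wedge1\big)\le L^Cq.
\end{equation}
In the rest of the proof we work with this pair.

\smallskip
{\em Step 2: Isolating an interval.} Let $m(t)=\int_{-L^2}^{L^2}(u_t+v_t)$ and $\Omega_Q=\{Q(\Pi)\le1\}$. Then $\P(\Omega_Q)\ge1-L^Cq$. By \eqref{eq:r2}, \eqref{eq:mean} and \eqref{eq:start},
\begin{equation}\label{eq:mass}
\E\Big(\one_{\Omega_Q}\int_0^tm(t')\,dt'\Big)\le Ce^t,\qquad0\le t\le T+1.
\end{equation}
With $M=e^{L/8}$, Markov's inequality gives
\begin{equation}\label{eq:M}
\P\Big(\int_0^{T+1}m(t)\,dt>M\Big)\le L^Cq.
\end{equation}
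By \eqref{eq:mass} we can also choose deterministic times $t_0\in[0,\frac18]$ and $t_1\in[\frac14,\frac12]$ such that
\begin{equation}\label{eq:times}
\E\big(\one_{\Omega_Q}m(t_i)\big)\le C,\qquad i=0,1.
\end{equation}
Each of $[-L^2,-L]$ and $[L,L^2]$ contains at least $L/3$ disjoint intervals of length $2L$. Among them we find deterministic intervals $I_-$ and $I_+$, one on each side, with $\E(\one_{\Omega_Q}\int_{I_\pm}(u_{t_0}+v_{t_0}))\le C/L$. With probability $1-o(1)$ both integrals are at most $L^{-1/2}$.

Let $\Omega_1\in\F_{t_1}$ be the event that $u_{t_1}=v_{t_1}=0$ on $I_-'\cup I_+'$. We apply Lemma \ref{lem:gap} to $u$ and to $v$, conditionally on $\F_{t_0}$, with $a=\frac18$ and time horizon $1$. Together with \eqref{eq:M} this shows that
\[
\P(\Omega_1)=1-o(1).
\]
Let $J$ be the interval between the midpoints of $I_-$ and $I_+$, and let
\[
\zeta=(T+1)\wedge\inf\{t\ge t_1:\ J\text{ is not isolated at time }t\}.
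\]
On $\Omega_1$ the interval $J$ is isolated during $[t_1,\zeta]$. We apply Lemma \ref{lem:gap} once more, conditionally on $\F_{t_1}$, now to the intervals $I_\pm'$ and with $a\downarrow0$. Using \eqref{eq:M} we get
\begin{equation}\label{eq:zeta}
\P(\Omega_1\cap\{\zeta<T+1\})\le L^Cq+Ce^{CT}Me^{-L/4}\le2L^Cq.
\end{equation}

\smallskip
{\em Step 3: Adding up the small boxes.} Let $n=\lfloor1/(4q)\rfloor$ and $\tau_k=\frac12+2k\delta^2$ for $0\le k\le n$. These times lie in $[\frac12,1]$. For $k<n$ let
\[
\Gamma_k=\{z\in[-\ell,\ell]:\ \Theta_{z,\delta}u_{\tau_k}\in\sB\}.
\]
By \eqref{eq:start} and Proposition \ref{prop:count}, the event $E_k=\{|\Gamma_k|\ge c\delta^{1-\kappa}\}\in\F_{\tau_k}$ has probability at least $c$. Define $X_k=0$ outside $E_k$, and on $E_k$ define
\[
X_k=\frac1{|\Gamma_k|}\int_{\Gamma_k}\Big(\delta^{-4}Q\big([\tau_k,\tau_{k+1}]\times[z-\delta,z+\delta]\big)\wedge1\Big)\,dz.
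\]
Then $0\le X_k\le1$, and $\E(X_k|\F_{\tau_k})\ge q\one_{E_k}$ by \eqref{eq:cell}. Since $J$ contains $[-\ell-1,\ell+1]$, Fubini's theorem gives
\begin{equation}\label{eq:slice}
Q([\tau_k,\tau_{k+1}]\times J)\ge\tfrac12\delta^3|\Gamma_k|X_k\ge c\delta^{4-\kappa}X_k.
\end{equation}

Multiplying $X_k$ by an $\F_{\tau_k}$-measurable factor, we obtain $\F_{\tau_{k+1}}$-measurable random variables $0\le Y_k\le X_k$ with $\E(Y_k|\F_{\tau_k})=q\one_{E_k}$. Their sum $Y$ satisfies
\[
\E Y\ge cnq\ge c/8,\qquad\E Y^2\le\E Y+2nq\,\E Y\le2\,\E Y.
\]
By the Paley--Zygmund inequality and \eqref{eq:slice}, there is an absolute constant $c_*>0$ such that
\begin{equation}\label{eq:created}
\P\big(Q([\tfrac12,1]\times J)\ge c_*q^{2-\kappa/2}\big)\ge c_*.
\end{equation}

\smallskip
{\em Step 4: Producing a mass difference.} We use the notation of Section \ref{sec:amplify} for the interval $J$. On $\Omega_1$ the process $e^{-t}Z_t$ is a nonnegative supermartingale during $[t_1,\zeta]$, and $Z_{t_1}\le m(t_1)$. Distinguishing whether or not $m(t_1)\le\sqrt K$, we obtain from \eqref{eq:times} and the maximal inequality that
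\begin{equation}\label{eq:K}
\P\Big(\Omega_1\cap\Big\{\sup_{t_1\le t\le1\wedge\zeta}Z_t\ge K\Big\}\Big)\le\frac C{\sqrt K}+o(1).
\end{equation}
Fix an absolute constant $K\ge1$ for which the first term on the right is at most $c_*/2$. Let
\[
\sigma=1\wedge\zeta\wedge\inf\{t\ge t_1:\ |D_t|\ge\e\text{ or }Z_t\ge K\}.
\]
By \eqref{eq:RZ} and \eqref{eq:char}, the drift of $D^2$ is at least $R-2\eta|D|\sqrt{3RZ}\ge\frac12R-D^2Z$ while $J$ is isolated. On $\{\sigma>t_1\}$ we have $|D|\le\e$ and $Z\le K$ during $[t_1,\sigma]$. Therefore
\[
\E\big(\one_{\Omega_1}Q([t_1,\sigma]\times J)\big)\le2(1+K)\e^2=2(1+K)q^{2-\kappa/4}.
\]
By Markov's inequality, the event in \eqref{eq:created} meets $\Omega_1\cap\{\sigma=1\}$ in a set of probability $o(1)$. Hence $\P(\Omega_1\cap\{\sigma<1\})\ge c_*-o(1)$. In view of \eqref{eq:zeta} and \eqref{eq:K}, the event
\[
\Omega_0=\Omega_1\cap\{|D_\sigma|\ge\e,\ Z_\sigma\le K\}\in\F_\sigma
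\]
has probability at least $c_*/4$ when $q$ is small.

\smallskip
{\em Step 5: Conclusion.} Fix $p\in(1,2)$ such that $p(1-\kappa/8)<1$. Both $p$ and $K$ are absolute constants. We may therefore fix $\eta=\min\{\eta_0,\eta_1\}$, with $\eta_1$ as in Proposition \ref{prop:amplify}. That proposition, \eqref{eq:zeta} and \eqref{eq:start} give
\[
\tfrac14c_*\,q^{p(1-\kappa/8)}\le C_2\big(e^{-\Lambda T}+2L^Cq+TL^Cq\big)\le Cq\log^C(1/q).
\]
This is false for all $q$ below an absolute constant $q_*>0$.
\end{proof}

The restriction to boundary configurations is easily removed.

\begin{corollary}\label{cor:sensitive}
Let $\eta$ be as in Theorem \ref{thm:sensitive}, and let $u_0\in\Ct$ satisfy $u_0(0)>0$. There is a constant $c(u_0)>0$ such that, for all $\eta$-admissible coefficients:
\begin{enumerate}
\item every $\rho$-pair with $\rho<1$ starting from $(u_0,u_0)$ satisfies $\E(Q(\Pi_0)\wedge1)\ge c(u_0)$;
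\item there are two solutions $u,v$ with initial value $u_0$, driven by the same white noise, such that $\P(u\not\equiv v\text{ on }\Pi_0)\ge c(u_0)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $s$ from Corollary \ref{cor:reach}(1), and apply \eqref{eq:cell} with $t=1-s$, $z=0$ and $\delta=\sqrt s$. The box in \eqref{eq:cell} is contained in $\Pi_0$, so
\[
\E(Q(\Pi_0)\wedge1)\ge s^2q_*\,\P(\Theta_{0,\sqrt s}\,u_{1-s}\in\sB).
\]
This proves (1). For (2), let $\rho_n\uparrow1$ and choose $\rho_n$-pairs starting from $(u_0,u_0)$, using (P1). By (P2) a subsequence converges in law to a $1$-pair $(u,v)$. The quantity $Q(\Pi_0)\wedge1$ is a bounded continuous function of $\rho$ and the two paths. Hence
\[
\E\Big(1\wedge\iint_{\Pi_0}(g(u)-g(v))^2\,dt\,dx\Big)\ge c(u_0),
\]
and (2) follows.
\end{proof}

\section{Applications to stochastic PDEs}\label{sec:appl}

In this section $\eta$ is the constant of Theorem \ref{thm:sensitive}.

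\medskip
\paragraph{\bf Super-Brownian motion}
The coefficient $g(u)=\sqrt u$ is invariant under the scaling \eqref{eq:scaled}, while the Lipschitz constant of $f$ is multiplied by $\delta^2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a translation, and a rescaling with small $\delta$, we may assume that $u_0(0)>0$, that $T\ge2$, and that the coefficients are $\eta$-admissible. Part (1) is then Corollary \ref{cor:sensitive}(2).

Suppose that (2) is false. We regard $W$ as a random element of the Polish space $C([0,T])^{\mathbb N}$ by testing it against an orthonormal basis of $L^2(\R)$. Then some solution on $[0,T]$ has the form $u=\Xi(W)$ with a measurable, non-anticipating map $\Xi$. Let $W^\perp$ be an independent white noise, and put
\[
W^\rho=\rho W+\sqrt{1-\rho^2}\,W^\perp,\qquad v^\rho=\Xi(W^\rho).
\]
Relative to the filtration of $(W,W^\perp)$, the process $(u,v^\rho)$ is a $\rho$-pair on $[0,T]$, and it can be continued by (P1). As $\rho\uparrow1$ we have $W^\rho\to W$ almost surely, and all $W^\rho$ have the same law. By Lusin's theorem, $v^\rho\to u$ in probability in $C([0,T];\Ct)$. Hence $Q(\Pi_0)\to0$ in probability. This contradicts Corollary \ref{cor:sensitive}(1).
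\end{proof}

\paragraph{\bf Other coefficients and bounded intervals}
The constant in Corollary \ref{cor:sensitive} does not depend on the coefficients. This allows us to localize both in space and in the values of the solution.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Multiplying the solution by a constant, we may assume that $(g^2)'(0)=1$. Choose $a_0>0$ such that $f$ is Lipschitz continuous and $|(g^2)'-1|\le\eta$ on $[0,a_0]$. Define
\[
\tilde f(a)=f(a\wedge a_0),\qquad\tilde g(a)=\big(g(a\wedge a_0)^2+(a-a_0)_+\big)^{1/2}.
\]
For small $\delta$ the rescaled coefficients $(\tilde f_\delta,\tilde g_\delta)$ are $\eta$-admissible. They agree with $(f_\delta,g_\delta)$ on $[0,a_0/\delta]$. We apply Corollary \ref{cor:sensitive}(2) to a translate of $\phi$ and translate back. This gives solutions $u,v$ on $\R$, with coefficients $(\tilde f_\delta,\tilde g_\delta)$, initial value $\phi$ and the same noise, which differ on $[0,2]\times\R$ with probability at least $c(\phi)>0$.

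Letting $\lambda\to\infty$ in \eqref{eq:mean} gives $\E\int_\R(u_t+v_t)\le2e^t\int_\R\phi$. Let $n$ be an integer so large that $\phi$ vanishes on $\pm[n,3n]$, and apply Lemma \ref{lem:gap} to these intervals with $M=e^{n/4}$. The probability that $u+v$ does not vanish on $[0,2]\times\pm[3n/2,5n/2]$ is then at most $C(\phi)e^{-n/4}$. Summing over $n$ and using the tightness in (P2), we find a number $N$, independent of $\delta$, such that
\begin{equation}\label{eq:confined}
u_t+v_t\le N\one_{[-N,N]}
\end{equation}
holds for all $t\le2$ with probability at least $1-c(\phi)/2$.

Let $\delta$ be so small that $N<a_0/\delta$ and $[-N,N]\subset\delta^{-1}(S-z)$. Stop the pair at the first time when \eqref{eq:confined} fails, or at time $2$ if this comes earlier. Up to that time, $u$ and $v$ solve the equation with coefficients $(f_\delta,g_\delta)$ on $\delta^{-1}(S-z)$, including the boundary conditions. With probability at least $c(\phi)/2$ they have already separated. Continue them by (P1) as a $1$-pair for this equation, and undo the scaling.
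\end{proof}

\begin{example}[Wright--Fisher noise]
Let $b\in\R$. Theorem \ref{thm:general} applies to the stochastic Fisher--KPP equation
\[
\partial_tu=\tfrac12\partial_x^2u+b\,u(1-u)+\sqrt{u(1-u)}\,\dot W,
\]
with both coefficients extended by zero for $u>1$. The case $b=0$ is the continuum stepping stone model. In the proof we have $a_0<1$, and the continuation can be constructed from Lipschitz approximations which vanish at $0$ and at $1$. Thus pathwise uniqueness fails among solutions with values in $[0,1]$.
\end{example}

\begin{remark}
The argument does not decide pathwise uniqueness for nonnegative solutions with $g(u)=u^\gamma$ and $\gamma\neq\frac12$. Proposition \ref{prop:amplify} depends on the fact that the quadratic variation of an isolated mass is determined, up to a small relative error, by the mass itself.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bar} M.T. Barlow, \emph{One dimensional stochastic differential equations with no strong solution}, J. London Math. Soc. (2) \textbf{26} (1982), 335--347.

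\bibitem{BPT} H. Brezis, L.A. Peletier, and D. Terman, \emph{A very singular solution of the heat equation with absorption}, Arch. Rational Mech. Anal. \textbf{95} (1986), 185--209.

\bibitem{BMP} K. Burdzy, C. Mueller, and E.A. Perkins, \emph{Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations}, Illinois J. Math. \textbf{54} (2010), 1481--1507.

\bibitem{Chen} Y.-T. Chen, \emph{Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration}, Ann. Probab. \textbf{43} (2015), 3359--3467.

\bibitem{HJ} M. Hefter and A. Jentzen, \emph{On arbitrarily slow convergence rates for strong numerical approximations of Cox--Ingersoll--Ross processes and squared Bessel processes}, Finance Stoch. \textbf{23} (2019), 139--172.

\bibitem{KS} N. Konno and T. Shiga, \emph{Stochastic partial differential equations for some measure-valued diffusions}, Probab. Theory Related Fields \textbf{79} (1988), 201--225.

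\bibitem{LXY} P.-S. Li, J. Xiong, and X. Yang, \emph{Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient}, arXiv:2611.26544.

\bibitem{MMP14} C. Mueller, L. Mytnik, and E. Perkins, \emph{Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients}, Ann. Probab. \textbf{42} (2014), 2032--2112.

\bibitem{MMP17} C. Mueller, L. Mytnik, and E. Perkins, \emph{On the boundary of the support of super-Brownian motion}, Ann. Probab. \textbf{45} (2017), 3481--3534.

\bibitem{MP} L. Mytnik and E. Perkins, \emph{Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case}, Probab. Theory Related Fields \textbf{149} (2011), 1--96.

\bibitem{NVW} J.M.A.M. van Neerven, M.C. Veraar, and L. Weis, \emph{Stochastic evolution equations in UMD Banach spaces}, J. Funct. Anal. \textbf{255} (2008), 940--993.

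\bibitem{Per} E. Perkins, \emph{Dawson--Watanabe superprocesses and measure-valued diffusions}, Lectures on probability theory and statistics (Saint-Flour, 1999), Lecture Notes in Math., vol. 1781, Springer, Berlin, 2002.

\bibitem{Rei} M. Reimers, \emph{One dimensional stochastic partial differential equations and the branching measure diffusion}, Probab. Theory Related Fields \textbf{81} (1989), 319--340.

\bibitem{Shi} T. Shiga, \emph{Two contrasting properties of solutions for one-dimensional stochastic partial differential equations}, Canad. J. Math. \textbf{46} (1994), 415--437.

\bibitem{Tsi} B. Tsirelson, \emph{Triple points: from non-Brownian filtrations to harmonic measures}, Geom. Funct. Anal. \textbf{7} (1997), 1096--1142.

\bibitem{Wal} J.B. Walsh, \emph{An introduction to stochastic partial differential equations}, \'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV, Lecture Notes in Math., vol. 1180, Springer, Berlin, 1986, pp. 265--439.

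\bibitem{Xio} J. Xiong, \emph{Super-Brownian motion as the unique strong solution to an SPDE}, Ann. Probab. \textbf{41} (2013), 1030--1054.

\bibitem{YW} T. Yamada and S. Watanabe, \emph{On the uniqueness of solutions of stochastic differential equations}, J. Math. Kyoto Univ. \textbf{11} (1971), 155--167.

\end{thebibliography}

\end{document}
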